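\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Nm}{\mathrm{Nm}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Integers expressible as the product of two binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
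\maketitle

\begin{abstract}
Let $f$ and $g$ be irreducible binary cubic forms over $\Q$, and suppose that the product of their discriminants is neither a square nor $-3$ times a square. We prove that a nonzero number is of the form $f(x,y)g(u,v)$ over $\Q$ if and only if it is of this form over every $\Q_p$. Equivalently, the K3 surfaces $nz^3=f(x,y)g(u,v)$ satisfy the Hasse principle. We make no assumption on the bad primes or on root numbers, and the result covers surfaces for which root numbers prevent the usual application of Swinnerton-Dyer's method. We also prove the Hasse principle for the analogous Calabi--Yau varieties in every dimension.

Our method is to find a set of cubic twists, defined by congruence conditions on the twist parameter and on its prime factors, on which the Selmer group is constant and is generated by the class of $g$. A theorem of Heath-Brown and Moroz shows that the values of $f$ supply a member of this set. The $3$-converse theorem recently announced by OpenAI then gives the rational point.
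\end{abstract}

\tableofcontents

\section{Introduction}

The values taken by a binary quadratic form at rational points are described by local conditions. For binary cubic forms this is false. Selmer's equation $3x^3+4y^3=5$ has a solution in every completion of $\Q$, but none in $\Q$. Nor is this failure rare. Every integer is a sum of two cubes in every $\Q_p$, yet Alp\"oge, Bhargava and Shnidman \cite{ABS} proved that the sums of two rational cubes and the remaining integers both have positive lower density. Koymans and Smith \cite{KS} then showed that the second set contains at least $31.95\%$ of all integers. Whether a given form represents $n$ is decided by the Mordell--Weil group of a cubic twist of an elliptic curve.

In this paper we show that a local description becomes possible again for the \emph{product} of two values. For example, a nonzero integer $n$ can be written as
\begin{equation}\label{eq:example}
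n=(x^3-xy^2-y^3)(u^3-uv^2-v^3),\qquad x,y,u,v\in\Q,
\end{equation}
if and only if $3\mid v_p(n)$ for every prime $p$ modulo which $x^3-x-1$ is irreducible. Although this resembles the two squares theorem, the variety behind it is a K3 surface.

\subsection{Main results}

We call $d\in\Q^\times$ \emph{exceptional} if $d$ or $-3d$ is a square. An irreducible binary cubic form has exceptional discriminant exactly when the cubic field it defines is cyclic or pure.

\begin{theorem}\label{main}
Let $f$ and $g$ be irreducible binary cubic forms over $\Q$. Assume that either
\begin{itemize}
\item[{\rm (a)}] $\Disc(f)\Disc(g)$ is not exceptional, or
\item[{\rm (b)}] $f$ and $g$ define the same cubic field, and $\Disc(g)$ is not exceptional.
\end{itemize}
Then, for every $n\in\Q^\times$, the equation $f(x,y)g(u,v)=n$ is soluble in $\Q$ if and only if it is soluble in $\Q_p$ for every prime $p$.
\end{theorem}

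There is no condition at the real place, since the forms have odd degree. The statement about \eqref{eq:example} is a case of the following consequence.

\begin{theorem}\label{norms}
Let $L=\Q(\theta)$ be a cubic field that is neither cyclic nor pure, and in which $3$ is not totally ramified. Then every norm from $L$ is the norm of an element $(x+y\theta)(u+v\theta)$ with $x,y,u,v\in\Q$.
\end{theorem}

The equation $nz^3=f(x,y)g(u,v)$ defines a triple cover of $\PP^1\times\PP^1$ with nine singular points of type $A_2$. Its minimal resolution $X_{f,g,n}$ is a K3 surface. Over $\overline\Q$ it is the generalized Kummer surface, studied by Shioda and Inose \cite{SI}, that is obtained by dividing the square of the Fermat cubic by a group of order $3$. We prove Theorem~\ref{main} in the following stronger form.

\begin{theorem}\label{k3}
Let $f$ and $g$ be as in Theorem~$\ref{main}$. If $X_{f,g,n}$ has a point over every $\Q_p$, then its rational points are Zariski dense.
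\end{theorem}

Skorobogatov \cite{Sk} conjectured that the Brauer--Manin obstruction is the only obstruction to the existence of rational points on K3 surfaces. Theorem~\ref{k3} confirms this for the surfaces above.

Earlier evidence for the conjecture comes from a method of Swinnerton-Dyer. He applied it with cubic twists to diagonal cubic surfaces \cite{SD}, and it was applied with quadratic twists to Kummer surfaces by Skorobogatov and Swinnerton-Dyer \cite{SSD}, Harpaz and Skorobogatov \cite{HS}, Harpaz \cite{Ha} and Morgan \cite{Mo}. These works assume that Tate--Shafarevich groups are finite. For elliptic curves over $\Q$, that assumption can now be replaced by the following theorem.

\begin{theorem}[{\cite[Thm.~1.1]{OA}}]\label{converse}
Let $E/\Q$ be an elliptic curve and let $p$ be a prime. If $\Sel_{p^\infty}(E)$ has $\Z_p$-corank $r\in\{0,1\}$, then the analytic and Mordell--Weil ranks of $E$ equal $r$, and $\Sha(E)$ is finite.
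\end{theorem}

This result is at present a preprint; Burungale and Tian \cite{BT} give an exposition of its proof for odd $p$. We use it once, in Proposition~\ref{points}, to know that $\Sha(E)$ is finite when $j(E)=0$ and $\#\Sel_3(E)\le 3$. All of our existence results depend on this.

Using Theorem~\ref{converse}, Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} obtained the first unconditional cases of the Hasse principle for K3 surfaces. They treat Kummer surfaces of product type having suitable primes of multiplicative reduction, and certain genus one pencils whose singular fibers lie over rational points.

On a quotient of a product of two genus one curves, Swinnerton-Dyer's method looks for a twist in which both curves are locally soluble and both Jacobians have Selmer corank $1$. In particular, both root numbers must be $-1$. For our surfaces such a twist need not exist: in Section~\ref{sec:root} we give infinitely many examples in which the two root numbers are always opposite. Theorem~\ref{k3} applies to these surfaces as well, because we carry out descent on only one of the two curves.

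\subsection{Variations and related results}

The same argument controls the ranks of the curves $E_{d,n}\colon y^2=x^3+dn^2$ of \cite{ABS} along polynomial sequences of arbitrary degree.

\begin{theorem}\label{poly}
Let $d$ be a nonzero integer that is not exceptional. Let $F\in\Q[t]$ be a product of linear factors over $\Q$ that is not a constant multiple of a cube. Then, for each $r\in\{0,1\}$, there are infinitely many $t\in\Q$ such that $E_{d,F(t)}$ has rank $r$. In particular, the rational points of the surface $y^2=x^3+dF(t)^2$ are Zariski dense.
\end{theorem}

Our method does not apply when all the discriminants involved are exceptional. Thus we prove nothing about products of diagonal forms, and nothing new about the density of sums of two cubes. We also do not prove weak approximation on $X_{f,g,n}$, although we can approximate the coordinate $(x:y)$ at any finite set of primes when $\Disc(g)$ is not exceptional.

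\subsection{Higher dimensions}

For $m$ binary cubic forms with nonzero discriminant, the equation $nz^3=\prod_{i=1}^m f_i(x_i,y_i)$ defines a triple cover of $(\PP^1)^m$. Over $\overline\Q$ it is birational to the $m$-dimensional Calabi--Yau manifold constructed by Cynk and Hulek \cite{CH} from an elliptic curve with an automorphism of order $3$.

\begin{theorem}\label{cy}
Let $m\ge3$, and let $f_1,\dots,f_m$ be irreducible binary cubic forms over $\Q$. Assume that either two of them satisfy the hypothesis of Theorem~$\ref{main}$, or three of them define linearly disjoint fields and do not all have exceptional discriminant. Let $n\in\Q^\times$. If the equation
\[
f_1(x_1,y_1)\cdots f_m(x_m,y_m)=n
\]
is soluble in every $\Q_p$, then it is soluble in $\Q$, and the rational points of the corresponding triple cover of $(\PP^1)^m$ are Zariski dense.
\end{theorem}

\section{Sketch of the proof of Theorem~\ref{main}}

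After exchanging $f$ and $g$ if necessary, we may assume that $d=\Disc(g)$ is not exceptional. We look for integers $x,y$ such that the curve
\[
C_t\colon g(u,v)=tw^3,\qquad t=n/f(x,y),
\]
has a rational point.

\subsubsection*{1. Three kinds of primes}

The Jacobian of $C_t$ has a $3$-isogeny whose kernel does not depend on $t$, and $C_t$ comes from a fixed cohomology class $\alpha_g$ with values in this kernel. The effect on the Selmer group of multiplying $t$ by a prime $q$ depends on the Frobenius of $q$ in the biquadratic field $\Q(\sqrt d,\sqrt{-3})$. For one of the three nontrivial elements the local condition at $q$ becomes stronger, for another it becomes weaker, and for the third the local cohomology vanishes. Following Mazur and Rubin \cite{MR}, we call primes of the third kind \emph{silent}.

\subsubsection*{2. Reducing the Selmer group to a single class}

We use finitely many primes of the first two kinds to make the dual Selmer group trivial and to make $\alpha_g$ generate the Selmer group. Each such prime changes the parity, so we need no assumption on root numbers. The primes are chosen by the Chebotarev density theorem, in the manner of \cite{SD,HS,MR}. They are to divide $f(x,y)$, so $f$ must have a root modulo each of them. This is where the hypothesis on the pair $(f,g)$ is used.

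\subsubsection*{3. Controlling the other prime factors of $f(x,y)$}

The conditions imposed so far are congruence conditions on $(x,y)$. By the theorem of Heath-Brown and Moroz \cite{HBM}, which extends Heath-Brown's theorem on $x^3+2y^3$, we may arrange that $f(x,y)$ has exactly one further prime factor. Since silence is a congruence condition, we may also arrange that this prime is silent. The Selmer group is then the one constructed in the second step, and Theorem~\ref{converse} gives a point on $C_t$.

\medskip

The theorem of Heath-Brown and Moroz was brought into the fibration method by Harpaz and Wittenberg \cite{HW}. The idea of writing down a point on one twist, while controlling a Selmer group through the prime factors of the twist parameter, comes from the work on Hilbert's tenth problem of Koymans and Pagano \cite{KP} and of Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS}. The latter paper also uses silent primes. Here the Selmer group is kept equal to the group generated by a prescribed torsor.

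\section{Binary cubic forms and Selmer groups in cubic twist families}\label{sec:selmer}

\subsection{The class of a binary cubic form}

For $e\in\Q^\times/\Q^{\times2}$, let $\chi_e$ be the character of $G_\Q$ attached to $\Q(\sqrt e)$, and let $M_e$ be the group $\F_3$ with $G_\Q$ acting through $\chi_e$. The Cartier dual of $M_e$ is $M_{-3e}$. Put
\[
\HH=\bigoplus_{e\in\Q^\times/\Q^{\times2}}H^1(\Q,M_e).
\]
We call the elements of the summand $H^1(\Q,M_e)$ \emph{homogeneous of degree $e$}. Angle brackets denote spans in $\HH$, and $\loc_q$ denotes restriction to $\Q_q$.

Let $g$ be an integral binary cubic form of discriminant $d\ne0$, and let $Z_g\subset\PP^1(\overline\Q)$ be its set of roots. The group of even permutations of $Z_g$ has order $3$, and $G_\Q$ acts on it by conjugation through $\chi_d$. We fix an identification of this group with $M_d$. Then $Z_g$ is an $M_d$-torsor, and so defines a class
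\[
\alpha_g\in H^1(\Q,M_d).
\]
This class is unramified at the primes not dividing $d$. It becomes trivial over a field exactly when $g$ has a root in that field.

\subsection{The curves $g(u,v)=tw^3$}

For $t\ne0$, let $C_t$ be the smooth plane cubic $g(u,v)=tw^3$. It is classical that its Jacobian is
\[
E_t\colon y^2=x^3+16dt^2.
\]
The line $w=0$ meets $C_t$ in $Z_g=\{P_1,P_2,P_3\}$. These points are collinear flexes, so $3P_i\sim P_1+P_2+P_3$ for each $i$. Hence the classes $P_i-P_j$ form a subgroup of $E_t$ of order $3$, which acts on $Z_g$ by even permutations. This identifies the subgroup with $M_d$, and shows that the class of $C_t$ in $H^1(\Q,E_t)$ is the image of $\alpha_g$.

Let $\varphi\colon E_t\to E_t'$ be the isogeny with kernel $M_d$. The dual isogeny $\widehat\varphi$ has kernel $M_{-3d}$. For a prime $p$ and $t\in\Q_p^\times$, put
\[
L_p(t)=\ker\bigl(H^1(\Q_p,M_d)\to H^1(\Q_p,E_t)\bigr)\simeq E'_t(\Q_p)/\varphi E_t(\Q_p).
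\]
This subgroup depends only on the class of $t$ modulo cubes, because the pair $(C_t,Z_g)$ does. It contains $\loc_p\alpha_g$ if and only if $C_t(\Q_p)\neq\emptyset$.

The groups $L_p(t)$ are the local conditions that define $\Sel_\varphi(E_t)$. By local Tate duality, their annihilators $L_p(t)^\perp\subset H^1(\Q_p,M_{-3d})$ are those that define $\Sel_{\widehat\varphi}(E'_t)$. The real place plays no role, since the modules have odd order.

\subsection{The local conditions}

From now on, assume that $d$ is not exceptional.

\begin{definition}
A prime $q\nmid6d$ is
\begin{itemize}
\item \emph{lowering} if $q\equiv2\pmod 3$ and $\chi_d(q)=1$;
\item \emph{raising} if $q\equiv2\pmod 3$ and $\chi_d(q)=-1$;
\item \emph{silent} if $q\equiv1\pmod 3$ and $\chi_d(q)=-1$.
\end{itemize}
\end{definition}

All three kinds occur, since $\Q(\sqrt d,\sqrt{-3})$ has degree $4$. The kind of $q$ depends only on its class in $(\Z/12d)^\times$ modulo squares, so we may also speak of silent residue classes.

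\begin{lemma}\label{local}
Let $q\nmid 6d$ be a prime, and let $t\in\Q_q^\times$.
\begin{itemize}
\item[{\rm (1)}] If $3\mid v_q(t)$, then $L_q(t)$ and $L_q(t)^\perp$ are the unramified subgroups.
\item[{\rm (2)}] If $q$ is silent, then $H^1(\Q_q,M_d)=H^1(\Q_q,M_{-3d})=0$.
\item[{\rm (3)}] If $q$ is lowering, then $H^1(\Q_q,M_d)$ has dimension $1$ and consists of unramified classes. If also $3\nmid v_q(t)$, then $L_q(t)=0$.
\item[{\rm (4)}] If $q$ is raising, then $H^1(\Q_q,M_{-3d})$ has dimension $1$ and consists of unramified classes. If also $3\nmid v_q(t)$, then $L_q(t)^\perp=0$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (1), the curve $E_t$ has good reduction and $q\neq3$, which gives the claim.

Let $M$ be $M_d$ or $M_{-3d}$. By local duality and the Euler characteristic formula,
\[
\dim H^1(\Q_q,M)=\dim H^0(\Q_q,M_d)+\dim H^0(\Q_q,M_{-3d}),
\]
and the unramified subgroup has dimension $\dim H^0(\Q_q,M)$. This proves (2) and the first assertions of (3) and (4).

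Now suppose that $3\nmid v_q(t)$. Then $E_t$ and $E'_t$ have additive reduction. Their component groups have order at most $4$, so each curve has at most three $3$-torsion points over the maximal unramified extension of $\Q_q$. The kernels of $\varphi$ and $\widehat\varphi$ are unramified, so they account for all of these points. Therefore
\[
E_t(\Q_q)[3]=H^0(\Q_q,M_d),\qquad E'_t(\Q_q)[3]=H^0(\Q_q,M_{-3d}).
\]
As $q\ne3$, every elliptic curve $E/\Q_q$ satisfies $\#E(\Q_q)/3E(\Q_q)=\#E(\Q_q)[3]$. If $q$ is lowering, we conclude that $E'_t(\Q_q)/3E'_t(\Q_q)=0$, and hence its quotient $L_q(t)$ vanishes. If $q$ is raising, we conclude that $E_t(\Q_q)/3E_t(\Q_q)=0$, and hence $L_q(t)^\perp$ vanishes.
\end{proof}

\subsection{Sets of twists with constant Selmer group}\label{sec:constant}

Fix a finite set $S$ of primes containing those that divide $6d$, and fix $t_p\in\Q_p^\times$ for each $p\in S$. Let $A$ be a finite set of lowering primes and $B$ a finite set of raising primes, both disjoint from $S$. We define finite groups
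\[
\Sel(A,B)\subset H^1(\Q,M_d),\qquad \Sel^*(A,B)\subset H^1(\Q,M_{-3d})
\]
by the following local conditions:
\[
\begin{array}{l|cccc}
&p\in S&q\in A&q\in B&\text{other primes}\\ \hline
\Sel(A,B)&L_p(t_p)&\text{zero}&\text{no condition}&\text{unramified}\\
\Sel^*(A,B)&L_p(t_p)^\perp&\text{no condition}&\text{zero}&\text{unramified}
\end{array}
\]
The two rows are dual to each other. Compared with the unramified condition, the condition in the first row has dimension one less at each prime of $A$, and one more at each prime of $B$. The Greenberg--Wiles formula \cite[8.7.9]{NSW} therefore gives
\begin{equation}\label{GW}
\dim\Sel(A,B)-\dim\Sel^*(A,B)=c_0-\#A+\#B,
\end{equation}
where $c_0$ does not depend on $A$ or $B$.

\begin{definition}
A number $t\in\Q^\times$ is \emph{adapted} to $(A,B)$ if
\begin{itemize}
\item[(1)] $t\in t_p\Q_p^{\times3}$ for all $p\in S$;
\item[(2)] $3\nmid v_q(t)$ for all $q\in A\cup B$; and
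\item[(3)] every prime $q\notin S\cup A\cup B$ with $3\nmid v_q(t)$ is silent.
\end{itemize}
\end{definition}

\begin{proposition}\label{points}
Suppose that $\Sel^*(A,B)=0$ and that $\dim\Sel(A,B)=r\le1$. Let $t$ be adapted to $(A,B)$. Then $E_t$ has rank $r$. If moreover $\alpha_g\in\Sel(A,B)$, then $C_t\simeq E_t$ over $\Q$.
\end{proposition}

\begin{proof}
By Lemma~\ref{local}, we have $\Sel_\varphi(E_t)=\Sel(A,B)$ and $\Sel_{\widehat\varphi}(E'_t)=\Sel^*(A,B)=0$. Neither $M_d$ nor $M_{-3d}$ has a nonzero $G_\Q$-invariant element. Hence $E_t(\Q)[3]=0$, and there is an exact sequence
\[
0\to\Sel_\varphi(E_t)\to\Sel_3(E_t)\to\Sel_{\widehat\varphi}(E'_t).
\]
It follows that
\[
\operatorname{rk}E_t(\Q)+\dim\Sha(E_t)[3]=\dim\Sel_3(E_t)=r\le1.
\]
In particular $\Sel_{3^\infty}(E_t)$ has corank at most $1$, so $\Sha(E_t)$ is finite by Theorem~\ref{converse}. The Cassels--Tate pairing on $\Sha(E_t)$ is then alternating and nondegenerate, so $\dim\Sha(E_t)[3]$ is even. Thus $\Sha(E_t)[3]=0$, and the rank is $r$.

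If $\alpha_g\in\Sel_\varphi(E_t)$, then the class of $C_t$ lies in $\Sha(E_t)[3]$, and so is trivial.
\end{proof}

\section{The Selmer group can be reduced to a single class}

We keep the notation of Section~\ref{sec:selmer}. The primes in $A$ and $B$ are provided by the following lemma.

\begin{lemma}\label{cheb}
Let $W\subset\HH$ be spanned by finitely many homogeneous classes. Let $\beta\notin W$ be homogeneous of degree $d$ $($resp.\ $-3d)$. Then there are infinitely many lowering $($resp.\ raising$)$ primes $q$ such that $\loc_q\beta\ne0$ and $\loc_q\gamma=0$ for every homogeneous $\gamma\in W$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_k$ be a homogeneous basis of $W$, and put $\gamma_0=\beta$. Let $e_i$ be the degree of $\gamma_i$, and represent $\gamma_i$ by a cocycle, which we denote by the same letter. Let
\[
K=\Q(\sqrt d,\sqrt{-3},\sqrt{e_1},\dots,\sqrt{e_k}).
\]
Since $[K:\Q]$ is prime to $3$, restriction embeds $H^1(\Q,M_{e_i})$ in the $\chi_{e_i}$-eigenspace of $\mathrm{Gal}(K/\Q)$ acting on $\Hom(G_K,\F_3)$. Distinct square classes give distinct eigenspaces. Therefore $\gamma_0,\dots,\gamma_k$ restrict to linearly independent homomorphisms, and
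\[
(\gamma_0,\dots,\gamma_k)\colon G_K\to\F_3^{k+1}
\]
is surjective.

Choose $\sigma\in G_\Q$ with $\chi_{-3}(\sigma)=-1$ and $\chi_{e_0}(\sigma)=1$. This is possible because $d$ is not exceptional. For $\tau\in G_K$ we have $\gamma_i(\tau\sigma)=\gamma_i(\tau)+\gamma_i(\sigma)$. After replacing $\sigma$ by a suitable $\tau\sigma$, we may thus assume that $\gamma_0(\sigma)=1$ and that $\gamma_i(\sigma)=0$ for $i\ge1$.

Take a finite Galois extension of $\Q$ that contains $K$ and through which all the cocycles factor. By the Chebotarev density theorem, infinitely many primes $q$ are unramified in it and have $\sigma$ as a Frobenius element. Apart from those dividing $6d$, these primes are lowering if $e_0=d$ and raising if $e_0=-3d$. The unramified class $\loc_q\gamma_i$ vanishes if and only if $\gamma_i(\sigma)\in(\sigma-1)M_{e_i}$. This holds for $i\ge1$. It fails for $i=0$, because $\sigma$ acts trivially on $M_{e_0}$.
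\end{proof}

Let $\alpha_1,\dots,\alpha_k$ be homogeneous classes. We consider the following condition.
\begin{itemize}
\item[$(*)$] For every homogeneous class $\beta\notin\langle\alpha_g\rangle$ of degree $d$ or $-3d$, there is an index $i$ with $\beta\notin\langle\alpha_g,\alpha_i\rangle$.
\end{itemize}

\begin{proposition}\label{reduce}
Suppose that $\alpha_g\in\Sel(\emptyset,\emptyset)$ and that $(*)$ holds. Then there are sets $A$ and $B$ as in \S$\ref{sec:constant}$ such that
\[
\Sel(A,B)=\langle\alpha_g\rangle,\qquad\Sel^*(A,B)=0,
\]
and such that each $q\in A\cup B$ satisfies $\loc_q\alpha_{i(q)}=0$ for some index $i(q)$.
\end{proposition}

\begin{proof}
We start with $A=B=\emptyset$ and add one new prime at a time, keeping $\alpha_g$ in $\Sel(A,B)$.

Suppose that $\Sel^*(\emptyset,B)$ contains some $\beta\ne0$. As $\beta$ has degree $-3d$, it does not lie in $\langle\alpha_g\rangle$. Choose $i$ as in $(*)$. Lemma~\ref{cheb}, applied with $W=\langle\alpha_g,\alpha_i\rangle$, gives a raising prime $q\notin S\cup B$ with $\loc_q\beta\ne0$ and $\loc_q\alpha_i=0$. Adding $q$ to $B$ replaces $\Sel^*(\emptyset,B)$ by the kernel of $\loc_q$ on it, which is a proper subgroup. It can only enlarge $\Sel(\emptyset,B)$. After finitely many steps we have $\Sel^*(\emptyset,B)=0$. We now fix $B$.

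Suppose next that $\Sel^*(A,B)=0$, and that $\Sel(A,B)$ contains some $\beta\notin\langle\alpha_g\rangle$. Choose $i$ as in $(*)$. Lemma~\ref{cheb} gives a lowering prime $q\notin S\cup A$ with
\[
\loc_q\beta\ne0,\qquad\loc_q\alpha_g=0,\qquad\loc_q\alpha_i=0.
\]
Adding $q$ to $A$ replaces $\Sel(A,B)$ by the kernel of $\loc_q$ on it. This kernel contains $\alpha_g$, and it has codimension exactly $1$ by Lemma~\ref{local}(3). The right side of \eqref{GW} also decreases by $1$, so $\Sel^*(A,B)$ remains trivial. After finitely many steps we have $\Sel(A,B)=\langle\alpha_g\rangle$.
\end{proof}

\section{Binary cubic forms represent silent primes}

We use the following theorem.

\begin{theorem}[Heath-Brown--Moroz {\cite[Thm.~2]{HBM}}]\label{hbm}
Let $f$ be an integral binary cubic form that is irreducible in $\Z[x,y]$. Let $a,b,N\in\Z$ with $N>0$, and let $h$ be the positive integer for which
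\[
P(x,y)=h^{-1}f(a+Nx,b+Ny)
\]
is a primitive integral polynomial. If no prime divides all the values of $P$ on $\Z^2$, then these values include infinitely many primes.
\end{theorem}

As before, $d$ is an integer that is not exceptional.

\begin{lemma}\label{primevalue}
Let $f$ be a primitive irreducible integral binary cubic form, and let $T$ be a finite set of primes containing those that divide $6d$. For each $p\in T$, let $(x_p,y_p)\in\Q_p^2$ satisfy $f(x_p,y_p)\ne0$. Then there is a pair $(x,y)\in\Z^2$ such that:
\begin{itemize}
\item[{\rm (1)}] for each $p\in T$, we have $f(x,y)\in f(x_p,y_p)\Q_p^{\times3}$, and $(x:y)$ is as close as we wish to $(x_p:y_p)$ in $\PP^1(\Q_p)$;
\item[{\rm (2)}] $f(x,y)$ has exactly one prime factor outside $T$, and this prime is silent.
\end{itemize}
\end{lemma}

\begin{proof}
Condition (1) is open, and it is unaffected by scaling either pair. So we may assume that $(x_p,y_p)\in\Z_p^2$, and the Chinese remainder theorem gives a pair $(a,b)\in\Z^2$ satisfying (1). Put
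\[
h=\prod_{p\in T}p^{v_p(f(a,b))}.
\]
Then $f(a,b)/h$ is prime to $12d$. Multiplying $(a,b)$ by an integer $c$ with no prime factor in $T$ preserves (1) and $h$, and multiplies $f(a,b)/h$ by $c^3$. Since $c^3\equiv c$ modulo squares, we may choose $c$ so that $f(a,b)/h$ lies in a silent class modulo $12d$.

Let $N_0$ be a large power of $\prod_{p\in T}p$, and let $N=hN_0$. The polynomial $P(x,y)=h^{-1}f(a+Nx,b+Ny)$ has integer coefficients, and it is congruent modulo $N_0$ to the constant $f(a,b)/h$. Thus no prime of $T$ divides any value of $P$.

If $p\notin T$, then $p\ge5$ and the substitution $(x,y)\mapsto(a+Nx,b+Ny)$ permutes $\F_p^2$. The reduction of $f$ is nonzero, so it vanishes at no more than three of the $p+1$ points of $\PP^1(\F_p)$. Hence $p$ does not divide all the values of $P$.

It follows that $P$ is primitive and that Theorem~\ref{hbm} applies. Any prime value of $P$ lies outside $T$ and is congruent to $f(a,b)/h$ modulo $12d$, so it is silent. If $N_0$ is large enough, the corresponding pair $(a+Nx,b+Ny)$ also satisfies (1).
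\end{proof}

\section{The Hasse principle for products of binary cubic forms}

Theorems~\ref{main}, \ref{k3} and \ref{cy} are special cases of the next result.

\begin{theorem}\label{general}
Let $f_1,\dots,f_k,g$ be primitive irreducible integral binary cubic forms, where $k\geq1$. Suppose that $d=\Disc(g)$ is not exceptional, and that the classes $\alpha_i=\alpha_{f_i}$ satisfy $(*)$. Let $n\in\Q^\times$, and suppose that
\begin{equation}\label{product}
f_1(x_1,y_1)\cdots f_k(x_k,y_k)\,g(u,v)=n
\end{equation}
is soluble in every $\Q_p$. Then it is soluble in $\Q$, and its rational solutions give a Zariski dense set of points on the triple cover $nz^3=f_1\cdots f_k\,g$ of $(\PP^1)^{k+1}$.
\end{theorem}

\begin{proof}
Let $S$ be a finite set of primes containing $2$, $3$, the primes dividing the discriminant of one of the forms, and the primes with $v_p(n)\ne0$. For each $p\in S$, choose a solution $((x_{i,p},y_{i,p})_i,(u_p,v_p))$ of \eqref{product} in $\Q_p$, and put $t_p=g(u_p,v_p)$. Then $C_{t_p}$ has a $\Q_p$-point, so $\loc_p\alpha_g\in L_p(t_p)$. Since $\alpha_g$ is unramified outside $S$, it lies in $\Sel(\emptyset,\emptyset)$. Let $A$, $B$ and $i(q)$ be given by Proposition~\ref{reduce}.

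Let $q\in A\cup B$. For $i=i(q)$, the form $f_i$ has a root in $\PP^1(\Q_q)$. This root is simple modulo $q$, because $q\notin S$. We may therefore choose $(x_{i,q},y_{i,q})\in\Z_q^2$ at which $f_i$ has valuation exactly $1$. For $i\ne i(q)$, we choose $(x_{i,q},y_{i,q})\in\Z_q^2$ at which $f_i$ is a unit.

Apply Lemma~\ref{primevalue} to each $f_i$, with $T=S\cup A\cup B$ and with these local points. We obtain pairs $(x_i,y_i)\in\Z^2$. Put
\[
t=\frac{n}{f_1(x_1,y_1)\cdots f_k(x_k,y_k)}.
\]
For $p\in S$ we have $t\in t_p\Q_p^{\times3}$, by \eqref{product}. For $q\in A\cup B$ we have $v_q(t)\equiv-1\pmod3$. Every other prime at which $t$ is not a unit is silent. Thus $t$ is adapted to $(A,B)$.

Since $g$ is irreducible, $\alpha_g\ne0$, and so $\dim\Sel(A,B)=1$. By Proposition~\ref{points}, the curve $C_t$ has infinitely many rational points $(u:v:w)$. None of them has $w=0$, and each gives a solution $g(u/w,v/w)=t$, and hence a solution of \eqref{product}.

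It remains to prove density. The curve $C_t$ is the fiber of the triple cover over the point $((x_i:y_i))_i\in(\PP^1)^k$. By Lemma~\ref{primevalue}(1), this point can be taken arbitrarily close to the image of any given solution of \eqref{product} in $\Q_2$. These images form a nonempty open subset of $\PP^1(\Q_2)^k$. So the fibers with infinitely many rational points lie over a Zariski dense subset of $(\PP^1)^k$. As the triple cover is irreducible of dimension $k+1$, these rational points are Zariski dense in it.
\end{proof}

\begin{proof}[Proof of Theorems $\ref{main}$, $\ref{k3}$ and $\ref{cy}$]
After changing $n$, we may assume that the forms are integral and primitive. If the smooth surface $X_{f,g,n}$ has a $\Q_p$-point, then by the implicit function theorem it has one with $z\ne0$. Such a point gives a solution of $f(x,y)g(u,v)=n$ in $\Q_p$. So in each case it suffices to label the forms in such a way that $d$ is not exceptional and $(*)$ holds. Note that $(*)$ remains true when further classes $\alpha_i$ are added.

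Suppose that two of the forms satisfy (a). The exceptional square classes form a group, so one of the two discriminants is not exceptional. Call that form $g$, and the other $f_1$. The degree of $\alpha_1$ is then neither $d$ nor $-3d$. Hence every class of degree $d$ or $-3d$ in $\langle\alpha_g,\alpha_1\rangle$ lies in $\langle\alpha_g\rangle$, and $(*)$ holds.

If two of the forms, say $f_1$ and $g$, satisfy (b), then $Z_{f_1}$ and $Z_g$ are isomorphic Galois sets. So $\alpha_1=\pm\alpha_g$, and $(*)$ holds.

Finally, suppose that $f_1$, $f_2$ and $g$ define linearly disjoint fields, and that $\Disc(g)$ is not exceptional. Then $G_\Q$ acts transitively on $Z_{f_1}\times Z_{f_2}\times Z_g$. We claim that $\alpha_1,\alpha_2,\alpha_g$ are linearly independent. If not, there is a nontrivial relation among those having some fixed degree $e$. Pushing out the corresponding torsors along this relation gives an equivariant surjection from $Z_{f_1}\times Z_{f_2}\times Z_g$ onto the trivial $M_e$-torsor. The latter has a fixed point, which contradicts transitivity. This proves the claim. Hence $\langle\alpha_g,\alpha_1\rangle\cap\langle\alpha_g,\alpha_2\rangle=\langle\alpha_g\rangle$, and $(*)$ holds.
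\end{proof}

To make the local conditions explicit, we use the following lemma.

\begin{lemma}\label{values}
Let $g$ be a binary cubic form over $\Q_p$ with nonzero discriminant, and let $V\subset\Q_p^\times$ be its set of nonzero values.
\begin{itemize}
\item[{\rm (1)}] If $g$ has a root in $\PP^1(\Q_p)$, then $V=\Q_p^\times$.
\item[{\rm (2)}] If $g$ defines the unramified cubic field, then $V$ is a coset of $\Z_p^\times\Q_p^{\times3}$.
\item[{\rm (3)}] If $p\ne3$ and $g$ defines the field $\Q_p(\sqrt[3]{\pi})$, where $\pi$ is a uniformizer, then $V=c\{1,\pi\}\Q_p^{\times3}$ for some $c\in\Q_p^\times$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $V$ is stable under multiplication by cubes. In case (1), the map $g$ is a submersion at a nonzero vector where it vanishes. Its image therefore contains a neighborhood of $0$, which gives the claim.

Two forms that define the same cubic field differ by a linear substitution and a scalar. So in case (3) we may take $g=u^3+\pi v^3$, and the claim holds because every element of $1+p\Z_p$ is a cube.

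In case (2) we may take $g$ integral and irreducible modulo $p$. Its values then have valuation divisible by $3$, and we must show that every unit $\epsilon$ is a value. If $p\ne3$, the smooth cubic $g=\epsilon w^3$ has a point over $\F_p$, which has $w\ne0$, and Hensel's lemma applies. If $p=3$, the reduction of $g$ is not a cube, so its gradient is nonzero at some vector in $\F_3^2$. After changing the sign of this vector if necessary, we have $g\equiv\epsilon$ there, and Hensel's lemma again applies.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{norms}$]
Let $g(u,v)=\Nm_{L/\Q}(u+v\theta)$, and let $V$ be its set of nonzero values over $\Q_p$. By Theorem~\ref{main}(b), it suffices to show that $V\cdot V$ contains every nonzero norm from $L\otimes\Q_p$. By our hypothesis at $3$, one of the cases of Lemma~\ref{values} applies. Since $1\in V$, we find that $V\cdot V$ equals $\Q_p^\times$, $\Z_p^\times\Q_p^{\times3}$ or $\pi^{\Z}\Q_p^{\times3}$, respectively. In each case this is the group of local norms.
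\end{proof}

The form in \eqref{eq:example} has discriminant $-23$ and has a simple root modulo $23$. So only cases (1) and (2) of Lemma~\ref{values} occur, and Theorem~\ref{main}(b) gives the criterion stated in the introduction.

\begin{remark}
Suppose that $f$ and $g$ define different fields, and that $\Disc(f)\Disc(g)$ is exceptional. Then $\alpha_f$ has degree $d$ or $-3d$, and it is trivial at every good prime where $f$ has a root. If it satisfies the local conditions at $S$, then no choice of $A$ and $B$ among such primes removes it from the Selmer groups. This is why these pairs are excluded from Theorem~\ref{main}.
\end{remark}

\section{Cubic twists of rank $0$ and rank $1$ along a polynomial}

To prove Theorem~\ref{poly}, we replace Theorem~\ref{hbm} by the following consequence of the theorem of Green, Tao and Ziegler on linear equations in primes.

\begin{theorem}[{\cite[Prop.~1.2]{HSW}}]\label{gtz}
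Let $T$ be a finite set of primes, let $R=\Z[1/p:p\in T]$, and let $e_1,\dots,e_k\in R$ be distinct. Let $(\lambda_p,\mu_p)\in\Q_p^2$ for $p\in T$, and let $C>0$. Then there are $\lambda,\mu\in R$ with $\lambda>C\mu>0$ such that $(\lambda,\mu)$ is as close as we wish to $(\lambda_p,\mu_p)$ for each $p\in T$, and
\[
\lambda-e_i\mu=u_i\ell_i\qquad(1\le i\le k),
\]
where $u_i\in R^\times$ and $\ell_1,\dots,\ell_k$ are distinct primes outside $T$.
\end{theorem}

\begin{proof}[Proof of Theorem $\ref{poly}$]
Take $g=v(u^2-dv^2)$. This form has discriminant $4d$, so $E_s\simeq E_{d,s}$ for all $s\neq0$. Moreover $\alpha_g=0$.

Homogenize $F$ to a binary form whose degree is divisible by $3$. Then make a linear change of variables so that the second variable is not a factor, and remove all cube factors. We obtain a form
\[
\Phi(\lambda,\mu)=c\prod_{i=1}^k(\lambda-e_i\mu)^{m_i},\qquad m_i\in\{1,2\},
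\]
with distinct $e_i\in\Q$ and with $k\ge1$. It suffices to find infinitely many $(\lambda:\mu)\in\PP^1(\Q)$ for which $E_{\Phi(\lambda,\mu)}$ has rank $r$.

Let $S$ be a finite set of primes that contains those dividing $6d$, and outside of which the $e_i$ are integral and $c$ and the differences $e_i-e_j$ ($i\neq j$) are units. For each $p\in S$, choose any $(\lambda_p,\mu_p)\in\Q_p^2$ with $t_p=\Phi(\lambda_p,\mu_p)\ne0$.

Condition $(*)$ holds for the single class $\alpha_1=0$. So Proposition~\ref{reduce} gives $A$ and $B$ with $\Sel(A,B)=\Sel^*(A,B)=0$. If $r=1$, add one more raising prime to $B$. Then $\Sel^*(A,B)$ remains trivial, and $\dim\Sel(A,B)=1$ by \eqref{GW}. In either case $\dim\Sel(A,B)=r$.

For $q\in A\cup B$, put $(\lambda_q,\mu_q)=(e_1+q,1)$. Define
\[
h_i=\prod_{p\in S\cup A\cup B}p^{v_p(\lambda_p-e_i\mu_p)}.
\]
The $p$-adic units $(\lambda_p-e_i\mu_p)/h_i$, for $p\mid 6d$, determine a class $c_i\in(\Z/12d)^\times$. By Dirichlet's theorem, there are distinct primes $q_1,\dots,q_k\notin S\cup A\cup B$ such that each class $c_iq_i^{-3}$ is silent. Put $(\lambda_{q_i},\mu_{q_i})=(e_i+q_i^3,1)$.

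Apply Theorem~\ref{gtz} with $T=S\cup A\cup B\cup\{q_1,\dots,q_k\}$ and $C>\max_i|e_i|$. Each $u_i$ is positive, so it is determined by its valuations, and we find that $u_i=h_iq_i^3$. Hence $\ell_i\equiv c_iq_i^{-3}\pmod{12d}$, and $\ell_i$ is silent.

The number $\Phi(\lambda,\mu)$ lies in $t_p\Q_p^{\times3}$ for $p\in S$. It has valuation $m_1$ at each prime of $A\cup B$, and valuation $3m_i$ at $q_i$. It is therefore adapted to $(A,B)$, and $E_{\Phi(\lambda,\mu)}$ has rank $r$ by Proposition~\ref{points}. Since $(\lambda_2:\mu_2)$ was an arbitrary point of $\PP^1(\Q_2)$ at which $\Phi$ does not vanish, we obtain infinitely many points $(\lambda:\mu)$.
\end{proof}

\section{An example in which the root numbers are always opposite}\label{sec:root}

Let
\[
f=x^3-xy^2-y^3,\qquad g=u^3+u^2v-2uv^2-v^3.
\]
These forms have discriminants $-23$ and $49$, so they satisfy hypothesis (a) of Theorem~\ref{main}. The form $g$ defines the cubic subfield of $\Q(\zeta_7)$, and is irreducible modulo every prime $p\not\equiv0,\pm1\pmod7$.

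\begin{proposition}\label{opposite}
Let $n\equiv7\pmod9$ be a product of primes congruent to $1$ modulo $3$. Let $s,t\in\Q^\times$ satisfy $st=n$, and suppose that the curves $f=sw^3$ and $g=tw^3$ have points over every $\Q_p$. Then their Jacobians have opposite root numbers.
\end{proposition}

\begin{proof}
The Jacobians are $y^2=x^3+k$, with $k=-368s^2$ and $k=784t^2$. We use the following formulas for the local root numbers $w_p$ of such a curve \cite[\S4]{VA}. For $p\ge5$,
\[
w_p=\begin{cases}
1&\text{if }v_p(k)\equiv0\pmod6,\\
\bigl(\frac{-3}{p}\bigr)&\text{if }v_p(k)\equiv2,4\pmod6,\\
\bigl(\frac{-1}{p}\bigr)&\text{if }v_p(k)\text{ is odd}.
\end{cases}
\]
If $k\in1+3\Z_3$, then $w_3=-1$ exactly when $k\equiv7\pmod9$.

Both forms are irreducible modulo $2$ and modulo $3$. After multiplying $s$ by a cube and dividing $t$ by the same cube, we may therefore assume that $s$ and $t$ are units at $2$ and at $3$. Each value of $k$ then lies in $16(1+4\Z_2)$, so both Jacobians have good reduction at $2$.

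Modulo $9$, the two values of $k$ are $s^2$ and $t^2$, and their product is $7^2$. So one of them is congruent to $7$ if and only if the other is. Hence the root numbers at $3$ agree.

Let $p\ge5$ with $p\ne23$. Both values of $k$ have even valuation at $p$. If $p\equiv1\pmod3$, then both root numbers equal $1$. Otherwise $p\nmid7n$, so $v_p(s)=-v_p(t)$, and the root numbers again agree.

At $23$, the first value of $k$ has odd valuation, so its root number is $\bigl(\frac{-1}{23}\bigr)=-1$. The form $g$ is irreducible modulo $23$, so $3\mid v_{23}(t)$, and the second root number is $1$. Multiplying over all places gives the result.
\end{proof}

Let $n$ be any of the infinitely many primes congruent to $43$ modulo $63$. Then $g$ has a root in $\Q_n$, and $f$ has a root in $\Q_{23}$. At every other prime, $n$ is a unit and $f$ has unit discriminant. By Lemma~\ref{values}, the equation $f(x,y)g(u,v)=n$ is thus soluble in every $\Q_p$. Theorem~\ref{k3} shows that $X_{f,g,n}$ has a Zariski dense set of rational points, although by Proposition~\ref{opposite} no locally soluble twist of the two curves has both root numbers equal to $-1$.

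\end{document}
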